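# The curves of genus at least two dominated by modular curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Baker, González-Jiménez, González and Poonen that, for each $g\ge2$, only finitely many curves of genus $g$ over $\mathbb Q$ are dominated by some $X_1(N)$. The proof is effective. We then treat all genera at once: up to degeneracy maps and finitely many exceptions, every $\mathbb Q$-morphism from an $X_1(N)$ onto a curve of genus at least two is the quotient map by a Fuchsian group. We also prove finiteness in each genus over every number field and over $\mathbb C$.

## 1. Introduction

Curves are smooth, projective and geometrically connected. We use the model of $X_1(N)$ over $\mathbb Q$ whose functions have rational expansions in $q=e^{2\pi i\tau}$. A *parametrization* of a curve $X$ over a field $k$ of characteristic zero is a nonconstant $k$-morphism $\varphi:X_1(N)_k\to X$. If one exists, $X$ is *modular over $k$*.

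### Previous results

Every elliptic curve over $\mathbb Q$ is modular. Baker, González-Jiménez, González and Poonen conjectured that, in contrast, there are only finitely many modular curves over $\mathbb Q$ of each genus $g\ge2$ [BGGP, Conjecture 1.1].

Extending the genus two case [GG], they proved finiteness and computability for *new* curves, whose differentials pull back into the new subspace. For general curves they proved finiteness only for restricted levels, such as prime powers. They knew no way to bound the level or to test whether a curve is modular [BGGP, Theorems 1.3 and 1.5, Remark 5.10]. They also asked about other ground fields [BGGP, Question 1.12]. As far as I know, the conjecture has remained open even for $g=2$.

For unrestricted genus, Derickx and Orlić [DO] conjectured that $X_0(p)\to X_0^+(p)$ is the only map of degree $>1$ from $X_0(p)$ to a curve of genus at least two. They proved this for small primes $p$.

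### New results

View a parametrization as a map on $\mathbb H^*=\mathbb H\cup\mathbb P^1(\mathbb Q)$, and put
$$\Gamma_\varphi=\{\gamma\in SL_2(\mathbb R):\varphi\circ\gamma=\varphi\text{ on }\mathbb H\}.$$
This group contains $\pm\Gamma_1(N)$ with index at most $\deg\varphi$. Call $\varphi$ *standard* if $\Gamma_\varphi\backslash\mathbb H^*\to X(\mathbb C)$ is an isomorphism.

Call a parametrization over $\mathbb Q$ *reduced* if it is not of the form $\varphi_0(m\tau)$, where $\varphi_0:X_1(M)\to X$ is a parametrization with $mM\mid N$ and $M<N$. Every parametrization over $\mathbb Q$ comes from a reduced one by a substitution $\tau\mapsto m\tau$.

**Theorem A.** *There are effectively computable absolute constants $C$ and $N_0$ with the following properties. Let $\varphi:X_1(N)\to X$ be a reduced parametrization over $\mathbb Q$ of a curve of genus $g\ge2$.*

1. *The product of the primes dividing $N$ is at most $g^C$, and $N\le g^{Cg}$.*
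2. *If $N>N_0$, then $\varphi$ is standard.*

**Corollary B.**

1. *For each $g\ge2$, the set of modular curves of genus $g$ over $\mathbb Q$ is finite and computable. It is decidable whether a given curve of genus at least two over $\mathbb Q$ is modular.*
2. *Taking all genera $g\ge2$ together, all but finitely many modular curves over $\mathbb Q$ are models of $\Gamma\backslash\mathbb H^*$ for a discrete group $\Gamma$ containing some $\Gamma_1(N)$.*
3. *For every prime $p>N_0$, each morphism of degree $>1$ from $X_0(p)_{\mathbb C}$ to a curve of genus at least two is isomorphic to $X_0(p)\to X_0^+(p)$.*

Nonstandard parametrizations exist. The curve $X_0^*(366)$ comes from a maximal discrete group and has an involution with quotient of genus two (see [BG]).

**Theorem C.** *Let $k$ have characteristic zero and be algebraically closed or finitely generated. For each $g\ge2$, only finitely many curves of genus $g$ are modular over $k$.*

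Since $X_1(N^2)$ dominates $X(N)$ over $\mathbb C$, only finitely many complex curves of each genus $g\ge 2$ are dominated by congruence modular curves. By Belyi's theorem, every curve over $\overline{\mathbb Q}$ occurs if the congruence condition is dropped.

These results rest on a bound for the Faltings height that involves neither the level nor the field.

**Theorem D.** *If $X$ has genus $g\ge2$ and is modular over a number field $K$, then*
$$h(\operatorname{Jac}X/K)\le g(2\log g+5).$$

I do not compute $N_0$ numerically. The classification in Theorem A(2) is proved only over $\mathbb Q$, and Theorem C does not cover arbitrary infinite algebraic extensions of $\mathbb Q$.

### Method and credit

Theorem D plays the integrality of $q$-expansions against the Schwarz lemma on the disc $|q|<1$. This is in the spirit of [BC] and [CDT], and the determinant we use is Arakelov's Wronskian. To bound the level, we apply to translates of $\varphi$ the positivity inequality behind de Franchis's theorem and Mumford's gap principle.

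In large genus we show that the fibres of $\varphi$ commute with a Hecke correspondence. This adapts the method of Ogg and Kenku–Momose [KM] for automorphisms. We then use the principle of Clozel and Ullmo [CU] that measure-preserving correspondences are modular, proving the case we need.

## 2. Preliminaries

From now on $X$ has genus $g\ge2$ and Jacobian $J$. The letter $C$ denotes an effectively computable absolute constant, which may change from line to line. Put
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad v(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.$$
We identify weight two cusp forms with differentials on $\mathbb H$.

**Gonality.** Let $\mu_N$ be the index of the image of $\Gamma_1(N)$ in $PSL_2(\mathbb Z)$, and let $g_N$ be the genus of $X_1(N)$. Then $g_N-1\le\mu_N/12$, and by [Ab],
$$\operatorname{gon}X_1(N)_{\mathbb C}\ \ge\ \tfrac7{800}\mu_N\ \ge\ \tfrac{21}{200}(g_N-1).\tag{2.1}$$

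**Newforms.** For $\varphi$ over $\mathbb Q$, there is an orthogonal decomposition
$$\varphi^*H^0(X_{\mathbb C},\Omega^1)=\bigoplus_fV_f,\qquad V_f\subset\operatorname{span}\{f(d\tau):d\mid N/N_f\},\tag{2.2}$$
where $f$ runs over newforms of levels $N_f\mid N$ [BGGP, Corollary 3.6]. By Carayol's theorem, $\operatorname{cond}J=\prod_fN_f^{\dim V_f}$.

**Integral models.** For $N\ge5$, generalized elliptic curves with an embedding of the group scheme of $N$th roots of unity give a smooth model of $X_1(N)$ over $\mathbb Z$. It is not proper. Its completion along $\infty$ is $\operatorname{Spf}\mathbb Z[[q]]$ [DI, §§9.3, 12.3].

For a curve of positive genus over a number field $K$, the smooth locus $\mathcal X^{\rm sm}$ of its minimal regular model has the Néron mapping property [LT, Theorem 1.1]. Thus a parametrization over $K$ extends to a morphism from the smooth model of $X_1(N)$ over $\mathcal O_K$ to $\mathcal X^{\rm sm}$.

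**Heights.** For an abelian variety $A/K$, let $\omega_A$ be the module of invariant differentials of its Néron model. Put $h(A/K)=\widehat{\deg}(\det\omega_A)/[K:\mathbb Q]$, with the metrics $\|\alpha\|^2=2^{-\dim A}\int|\alpha\wedge\bar\alpha|$. The stable height $h(A)$ satisfies
$$-\tfrac32\dim A\le h(A)\le h(A/K).\tag{2.3}$$
The lower bound is due to Bost; see [GR].

On a compact Riemann surface put $\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta$ for holomorphic differentials $\eta$. The wedge of an orthonormal basis then has norm one. The shortest period has length
$$\rho(X)=\min_{0\ne\gamma\in H_1(X,\mathbb Z)}\ \sup_{\|\eta\|=1}\Big|\int_\gamma\eta\Big|.$$
Write $\operatorname{avg}_\sigma$ for the average over embeddings $\sigma:K\to\mathbb C$. The matrix lemma of Masser and Autissier, in the form [GR, Théorème 1.1], gives
$$\operatorname{avg}_\sigma\rho(X_\sigma)^{-2}\le14\max(1,h(J),\log g!).\tag{2.4}$$

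**Lemma 2.1.** *Let $\varphi$ be reduced. Then $u(x)\in\Gamma_\varphi$ only if $x\in\mathbb Z$. For $y\in\mathbb Z$, we have $v(y)\in\Gamma_\varphi$ only if $N\mid y$.*

*Proof.* Write $\{x:u(x)\in\Gamma_\varphi\}=\frac1m\mathbb Z$. Every element of $\Gamma_\varphi$ has a power in $SL_2(\mathbb Z)$, so its trace is an algebraic integer. The trace of $u(1/m)v(N)$ is $2+N/m$, so $m\mid N$.

The map $\varphi_0(\tau)=\varphi(\tau/m)$ is invariant under $\Gamma(N)$, $u(1)$ and $v(N/m)$. Let $M$ be the least positive integer such that it is invariant under $v(M)$. Then $mM\mid N$.

Row reduction modulo each prime power dividing $N$ shows that $\Gamma(N)$, $u(1)$ and $v(M)$ generate $\Gamma_1(M)$. So $\varphi_0$ is a map on $X_1(M)$. It is defined over $\mathbb Q$ because its $q$-expansions are rational. Since $\varphi$ is reduced, $M=N$ and $m=1$. ∎

## 3. The height bound

**Lemma 3.1.** *Give a compact Riemann surface $X$ of genus at least two its metric of curvature $-1$. If $\eta$ is holomorphic and $\|\eta\|=1$, then $|\eta(x)|\le2+1/\rho(X)$ for all $x\in X$.*

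*Proof.* Let $r$ be the injectivity radius at $x$. If $\sinh r\ge1/2$, the disc $|z|<\sqrt5-2$ in the Poincaré coordinate at $x$ embeds in $X$. The mean value inequality gives $|\eta(x)|\le(2\sqrt\pi(\sqrt5-2))^{-1}<2$.

Otherwise, by the collar theorem [Bu, §4.1], $x$ lies in the collar of a simple closed geodesic $\gamma$ of length $l<1$. This collar is
$$\{|\operatorname{Im}w|<\theta_0\}/l\mathbb Z,\qquad ds=\frac{|dw|}{\cos(\operatorname{Im}w)},\qquad\cos\theta_0=\tanh(l/2).$$
If $x$ has $\operatorname{Im}w=\theta$, then $\sinh r=\sinh(l/2)/\cos\theta$. Hence $\cos\theta\ge l$ and
$$s:=\theta_0-|\theta|\ge\cos\theta-\cos\theta_0\ge\tfrac12\cos\theta .$$

Write $\eta=\sum_nb_ne^{2\pi inw/l}dw$. Parseval's identity gives
$$l\sum_n|b_n|^2\int_{-\theta_0}^{\theta_0}e^{-4\pi ny/l}\,dy\le1.$$
Restrict the integral to $[\theta-s,\theta]$ for $n>0$ and to $[\theta,\theta+s]$ for $n<0$. Cauchy–Schwarz then gives, at $x$,
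$$\Big|\sum_{n\ne0}b_ne^{2\pi inw/l}\Big|^2\le\frac{8\pi}{l^2}\sum_{n\ge1}\frac n{e^{4\pi ns/l}-1}\le\frac\pi{12s^2}.$$
Therefore $|\eta(x)|\le2+|b_0|$.

Since $\theta_0>1$, we also have $|b_0|\le l^{-1/2}$. Now $\int_\gamma\eta=lb_0$. If $\gamma$ is null-homologous, then $b_0=0$. If not, the same estimate for all unit differentials gives $\rho(X)\le l^{1/2}$, so $|b_0|\le1/\rho(X)$. ∎

**Proof of Theorem D.** Let $P=\varphi(\infty)$, and let $e$ be the ramification index of $\varphi$ at $\infty$. Let $n_i-1$ be the orders of vanishing of holomorphic differentials at $P$, so that
$$1=n_1<\dots<n_g\le2g-1.$$
Write $\varphi^*\omega=\sum_{m\ge1}a_m(\omega)q^m\,dq/q$, and define
$$\lambda_i(\omega)=\frac{a_{en_i}(\omega)}e,\qquad\Lambda=\lambda_1\wedge\dots\wedge\lambda_g:\ \det H^0(X,\Omega^1)\to K.$$
The division by $e$ makes both of the following estimates independent of $e$.

*Finite places.* Fix a finite place of $K$, with valuation ring $\mathcal O$. Let $t$ be a formal parameter on $\mathcal X^{\rm sm}_{\mathcal O}$ along the section $P$. Since $\varphi$ extends to the integral models,
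$$t\circ\varphi=cq^e+\cdots\in\mathcal O[[q]],\qquad c\ne0.$$
The Abel–Jacobi map extends to a map from $\mathcal X^{\rm sm}$ to the Néron model of $J$. Hence $\omega_J\otimes\mathcal O$ has a basis of the form
$$\omega_i=(b_it^{n_i-1}+\cdots)\,dt\in\mathcal O[[t]]\,dt,\qquad b_i\ne0.$$
The matrix $(\lambda_i(\omega_j))$ is triangular, with diagonal entries $b_ic^{n_i}$. So $\Lambda\ne0$ and $\Lambda(\det\omega_J)\subset\mathcal O_K$. It follows that
$$h(J/K)\le\operatorname{avg}_\sigma\log\|\Lambda\|_\sigma.\tag{3.1}$$

*Infinite places.* Put $B_\sigma=2+1/\rho(X_\sigma)$. The conjugate $\varphi_\sigma$ induces a holomorphic map from the whole disc $|q|<1$ to $X_\sigma$. By Schwarz–Pick and Lemma 3.1, a unit differential $\eta$ satisfies
$$\Big|\sum_m a_m(\eta)q^{m-1}\Big|\le\frac{2B_\sigma}{1-|q|^2}.$$
Cauchy's estimate on $|q|^2=1-1/m$ gives
$$|a_m(\eta)|\le4mB_\sigma.\tag{3.2}$$
Evaluate $\Lambda$ on an orthonormal basis with vanishing orders $n_i-1$. The matrix is again triangular, so
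$$\|\Lambda\|_\sigma\le\prod_i4n_iB_\sigma\le(8gB_\sigma)^g.$$

*Conclusion.* Put $H=\max(h(J/K),g\log g)$. By (2.4), $\operatorname{avg}_\sigma B_\sigma^2\le8+28H\le36H$. Concavity of the logarithm gives
$$h(J/K)\le g\operatorname{avg}_\sigma\log(8gB_\sigma)\le g\log(48g\sqrt H).\tag{3.3}$$
If $x=h(J/K)/g\ge\log g$, this says $x\le\log48+\frac32\log g+\frac12\log x$. That inequality fails for $x\ge2\log g+5$. ∎

In genus two we will need a variant. For $K=\mathbb Q$, choose the parameter $t$ over $\mathbb Z$, and write $t\circ\varphi=\sum c_iq^i\in\mathbb Z[[q]]$.

**Lemma 3.2.** *Let $\ell$ be a prime, and suppose $m$ is the least index prime to $\ell$ with $c_m\ne0$. Then $\log|c_m|\le Cg\log g$.*

*Proof.* We have $t\circ\varphi=t_0(q^\ell)+c_mq^m+O(q^{m+1})$ for a polynomial $t_0$ without constant term. If $\omega=(b+\cdots)dt$, the coefficient of $q^m$ in $\int\varphi^*\omega$ is therefore $a_m(\omega)/m=bc_m$.

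Replace $\lambda_1$ by $a_m/m$ in the proof above. The matrices remain triangular. The new determinant is nonzero and maps $\det\omega_J$ into $c_m\mathbb Z$. By (3.2) it obeys the same archimedean bound. So $h(J/\mathbb Q)+\log|c_m|$ is at most the right side of (3.3). Now use Theorem D and (2.3). ∎

**Corollary 3.3.** *Let $X$ be modular over $K$. The conductor of $J$, and the product of the primes of bad reduction of $X$, both have norm at most $g^{Cg[K:\mathbb Q]}$.*

*Proof.* The minimal regular model has a section. For this model, the arithmetic Noether formula of Faltings, Moret-Bailly and Saito [MB, Sa] reads
$$12h(J/K)=\frac{\bar\omega^2+\sum_{\mathfrak p}\Delta_{\mathfrak p}\log \mathrm N\mathfrak p}{[K:\mathbb Q]}+\operatorname{avg}_\sigma\delta(X_\sigma)+cg.$$
Here $c$ is an explicit absolute constant, $\bar\omega$ is the Arakelov dualizing sheaf, $\delta$ is Faltings' invariant, and $\Delta_{\mathfrak p}$ is minus the Artin conductor of the model.

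We have $\bar\omega^2\ge0$, without any semistability hypothesis [Su], and $\delta\ge-2g\log(2\pi^4)$ [Wi]. Also $\Delta_{\mathfrak p}=f_{\mathfrak p}+n_{\mathfrak p}-1$, where $f_{\mathfrak p}$ is the conductor exponent of $J$ and $n_{\mathfrak p}$ is the number of geometric components of the fibre [Li, Proposition 1]. Thus $\Delta_{\mathfrak p}\ge f_{\mathfrak p}$, and $\Delta_{\mathfrak p}\ge1$ at bad primes of $X$. Apply Theorem D. ∎

## 4. Bounding the level

The level of a reduced parametrization can have prime factors that do not divide the conductor; $X_0(22)$ is an example. We now control these, and the exponents in the level. Throughout this section $\varphi$ is reduced.

For cusp forms on a congruence subgroup $\Gamma$ of index $\mu$ in $PSL_2(\mathbb Z)$, put
$$\langle a,b\rangle=\frac1\mu\cdot\frac i2\int_{\Gamma\backslash\mathbb H}a\wedge\bar b.$$
This is independent of $\Gamma$ and invariant under $GL_2^+(\mathbb Q)$. Extend it to $g$-tuples by summation.

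Choose an orthonormal basis $\eta_1,\dots,\eta_g$ of differentials on $X_{\mathbb C}$, adapted to (2.2). Put
$$\mathbf f=(\varphi^*\eta_1,\dots,\varphi^*\eta_g).$$
Each coordinate has squared norm $\deg\varphi/\mu_N$.

**Lemma 4.1.** *If $\gamma\in GL_2^+(\mathbb Q)$ and $\varphi\gamma\ne\varphi$, then $\operatorname{Re}\langle\gamma^*\mathbf f,\mathbf f\rangle\le\|\mathbf f\|^2/g$.*

*Proof.* Regard $\varphi$ and $\varphi\gamma$ as maps on one modular curve, of index $\mu$. Both have degree $d=\mu\|\mathbf f\|^2/g$. By the Lefschetz formula, their number of coincidences, counted with multiplicity, is
$$2d-2\mu\operatorname{Re}\langle\gamma^*\mathbf f,\mathbf f\rangle.$$
This number is nonnegative. ∎

**Lemma 4.2.** *Let $\ell>100$ be a prime not dividing $N'$. Let $\mathbf a$ be a tuple of cusp forms on $\Gamma_1(N')$, and let $\mathbf b$ be a tuple of cusp forms fixed by $u(1/\ell)$. Then*
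$$(\|\mathbf a\|+\|\mathbf b\|)^2\le2.54\,\|\mathbf a+\mathbf b\|^2.$$

*Proof.* Put $P^+=\frac1\ell\sum_{j=0}^{\ell-1}u(j/\ell)^*$. Then
$$T_\ell\mathbf a=\ell\,(\tau/\ell)^*P^+\mathbf a+(\ell\tau)^*\langle\ell\rangle\mathbf a.$$
Since $\|T_\ell\|\le2\sqrt\ell$, we get $\|P^+\mathbf a\|\le\kappa\|\mathbf a\|$ with $\kappa=(2\sqrt\ell+1)/\ell\le0.21$. Hence
$$|\langle\mathbf a,\mathbf b\rangle|=|\langle P^+\mathbf a,\mathbf b\rangle|\le\kappa\|\mathbf a\|\|\mathbf b\|.$$
It follows that $\|\mathbf a+\mathbf b\|^2\ge\frac{1-\kappa}2(\|\mathbf a\|+\|\mathbf b\|)^2$. ∎

In the next three propositions, $\ell$ is a prime dividing $N$, and $N=\ell^rN'$ with $\ell\nmid N'$. Put $s=\operatorname{ord}_\ell(\operatorname{cond}J)$.

**Proposition 4.3.** *If $g\ge3$ and $\ell>100$, then $s\ge g/8$.*

*Proof.* Let $g_0=\sum_{\ell\nmid N_f}\dim V_f$. Form $\mathbf f_0$ from $\mathbf f$ by replacing with zero the coordinates in the spaces $V_f$ with $\ell\mid N_f$. Then
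$$\langle\mathbf f,\mathbf f_0\rangle=\|\mathbf f_0\|^2=(g_0/g)\|\mathbf f\|^2.$$
By (2.2), $\mathbf f_0=\mathbf a+\mathbf b$, where $\mathbf a$ has level $N'$ and $\mathbf b$ is fixed by $u(1/\ell)$. In particular, $\mathbf a$ is fixed by $v(N/\ell)$.

Put $P^-=\frac1\ell\sum_{j=0}^{\ell-1}v(jN/\ell)^*$. Lemmas 2.1 and 4.1 give $\|P^\pm\mathbf f\|^2\le(1/\ell+1/g)\|\mathbf f\|^2$. Therefore
$$\|\mathbf f_0\|^2=\langle P^-\mathbf f,\mathbf a\rangle+\langle P^+\mathbf f,\mathbf b\rangle\le(1/\ell+1/g)^{1/2}\,\|\mathbf f\|\,(\|\mathbf a\|+\|\mathbf b\|).$$
By Lemma 4.2, $g_0/g\le2.54(1/100+1/3)<7/8$. Finally, $s\ge g-g_0$. ∎

**Proposition 4.4.** *For every $g\ge2$, we have $r\le s+2+\operatorname{ord}_\ell2$.*

*Proof.* Put $y=\ell^{s+2}N'$, $u=u(1/\ell)$ and $v=v(y)$. Separate the terms in (2.2) according to whether $\ell$ divides $d$. This gives $\mathbf f=\mathbf a+\mathbf b$, where $\mathbf a$ has level $\ell^sN'$ and $u^*\mathbf b=\mathbf b$. Both $v$ and
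$$uvu^{-1}=\begin{pmatrix}1+y/\ell&-y/\ell^2\\y&1-y/\ell\end{pmatrix}$$
lie in $\Gamma_1(\ell^sN')$. So $u^*\mathbf f-\mathbf f=u^*\mathbf a-\mathbf a$ is fixed by $v$.

This tuple is the derivative of the map
$$D:\mathbb H^*\to J(\mathbb C),\qquad D(\tau)=[\varphi(u\tau)-\varphi(\tau)].$$
Hence $D\circ v-D$ is constant. It is zero, because $v$ fixes the cusp $0$. By Lemma 2.1, $D$ is not identically zero.

A nonzero point of $J$ has at most two expressions as $[P-Q]$. Indeed, a second expression $[P'-Q']$ gives distinct linearly equivalent divisors $P+Q'$ and $P'+Q$. Then $X$ has a hyperelliptic involution $\iota$, and $(P',Q')=(\iota Q,\iota P)$.

So two of $\varphi(\tau),\varphi(v\tau),\varphi(v^2\tau)$ coincide whenever $D(\tau)\ne0$. By the identity theorem, $\varphi v^2=\varphi$. Lemma 2.1 gives $N\mid2y$. ∎

The inequality in Proposition 4.3 gives nothing when $g=2$. In that case we reduce modulo $\ell$.

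**Proposition 4.5.** *If $g=2$, then $\ell\le C$.*

*Proof.* By Lemma 2.1, $t\circ\varphi$ is not a series in $q^\ell$, so the coefficient $c_m$ of Lemma 3.2 exists. By that lemma and Corollary 3.3, it suffices to reach a contradiction when $\ell>300$, $X$ has good reduction at $\ell$, and $\ell\nmid c_m$.

Now $s=0$, so $r\le2$. We can write $\mathbf f=\sum_{i=0}^r(\ell^i\tau)^*\mathbf a_i$ with each $\mathbf a_i$ of level $N'$. At most two applications of Lemma 4.2 give
$$\sum_i\|\mathbf a_i\|\le3\|\mathbf f\|.\tag{4.1}$$
The element $v(N/\ell)$ fixes the terms with $i<r$ but does not fix $\varphi$. By Lemma 4.1,
$$2\|\mathbf a_r\|\ge\|v(N/\ell)^*\mathbf f-\mathbf f\|\ge\|\mathbf f\|.\tag{4.2}$$
Since $X$ has gonality two, (2.1) gives
$$\|\mathbf f\|^2=2\deg\varphi/\mu_N\ge7/800.\tag{4.3}$$

Let $Y=X_1(N')$, and let $j:X\to J$ be the Abel–Jacobi map based at $\varphi(\infty)$. The maps $\tau\mapsto\ell^i\tau$ induce a surjection $J_1(N)\to J_1(N')^{r+1}$ over $\mathbb Q$. The expression for $\mathbf f$ shows that $\varphi_*$ kills the identity component of its kernel. So there are $n\ge1$ and $\mathbb Q$-morphisms $\alpha_i:Y\to J$ with $\alpha_i(\infty)=0$ such that
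$$n\,j\varphi(\tau)=\sum_i\alpha_i(\ell^i\tau),\qquad\alpha_i^*(\eta_1,\eta_2)=n\mathbf a_i.$$

The tuple $\mathbf f$ is invariant under $\Gamma_1(N')\cap\Gamma_0(\ell^r)$, and by Lemma 4.1 so is $\varphi$. Use bars for reduction modulo $\ell$. The special fibre of the smooth model of $X_1(N)$ is the Igusa cover of the ordinary locus of $\bar Y$. Its Galois group $(\mathbb Z/\ell^r)^\times$ acts by diamond operators, which fix $\varphi$. So the reduction of $\varphi$ descends to a morphism $\bar\varphi:\bar Y\to\bar X$. Comparing $q$-expansions gives
$$n\,j\bar\varphi=\sum_i\bar\alpha_i\circ\mathrm{Frob}^i.$$
Since $\ell\nmid mc_m$, the map $\bar\varphi$ is nonconstant and separable. Riemann–Hurwitz gives $\deg\bar\varphi\le g_{N'}-1\le\mu_{N'}/12$.

Let $\Theta$ be the principal polarization. On pointed maps $\alpha:\bar Y\to\bar J$, the function $Q(\alpha)=\deg\alpha^*\Theta$ is a positive definite quadratic form. We have
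$$Q(j\bar\varphi)=2\deg\bar\varphi,\qquad Q(\bar\alpha_i\circ\mathrm{Frob}^i)=\ell^in^2\mu_{N'}\|\mathbf a_i\|^2,$$
because degrees are preserved under specialization. The triangle inequality and (4.1)–(4.3) now give
$$\sqrt{1/6}\ \ge\ \ell^{r/2}\|\mathbf a_r\|-\sum_{i<r}\ell^{i/2}\|\mathbf a_i\|\ \ge\ \big(\tfrac12\sqrt\ell-3\big)\sqrt{7/800}.$$
This is false for $\ell>300$. ∎

**Proof of Theorem A(1).** Let $\operatorname{rad}N$ be the product of the primes dividing $N$. For $g\ge3$, Proposition 4.3 and Corollary 3.3 give
$$\frac g8\sum_{\ell\mid N,\ \ell>100}\log\ell\le\log\operatorname{cond}J\le Cg\log g.$$
So $\operatorname{rad}N\le g^C$. For $g=2$ the same bound follows from Proposition 4.5. Proposition 4.4 then gives $N\le(\operatorname{cond}J)(\operatorname{rad}N)^3\le g^{Cg}$. ∎

## 5. Large genus

**Proposition 5.1.** *Let $\varphi:X_1(N)\to X$ be a parametrization over $\mathbb Q$. If $g>20(\ell+1)$ for some prime $\ell\nmid N$, then $\varphi$ is standard.*

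*Proof.* Put $Y=X_1(N)_{\mathbb C}$ and $d=\deg\varphi$. Let $T=T_\ell$, and let $R$ be the correspondence $R(y)=\varphi^*(\varphi(y))$.

*Step 1: $RT=TR$ as correspondences.* On differentials, $R$ acts as $d$ times the orthogonal projection onto the space (2.2). That space is spanned by eigenvectors of the normal operator $T$. So $RT$ and $TR$ induce the same endomorphism of $\operatorname{Jac}Y$. For all $y,y'\in Y$, we therefore have a linear equivalence
$$RT(y)+TR(y')\sim TR(y)+RT(y').$$
These effective divisors have degree $2d(\ell+1)$. By (2.1) and Riemann–Hurwitz,
$$\operatorname{gon}Y\ge\tfrac{21}{200}\,d(g-1)>2d(\ell+1),$$
so they are equal. Thus $RT(y)-TR(y)$ is independent of $y$. Any given point lies in its support for only finitely many $y$, so it is zero.

*Step 2: $R$ preserves hyperbolic area.* Let $\nu$ be the hyperbolic area form of $\Gamma_1(N)\backslash\mathbb H$. Correspondences act on area forms by summing pullbacks over local branches. Write $R^*\nu=F\nu$. The function $F$ is nonnegative and integrable, with mean $d$.

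Since $T^*\nu=(\ell+1)\nu$, Step 1 gives
$$F(y)=\frac1{\ell+1}\sum_{y'\in T(y)}F(y').$$
By concavity, $\sqrt{F(y)}\ge\frac1{\ell+1}\sum_{y'\in T(y)}\sqrt{F(y')}$. The two sides have the same integral, so equality holds almost everywhere. By strict concavity, $F(y')=F(y)$ for almost all $y$ and all $y'\in T(y)$.

As an element of $L^1_{\rm loc}(\mathbb H)$, $F$ is therefore invariant under $\Gamma_1(N)$ and $\tau\mapsto\tau/\ell$. Its stabilizer is closed and contains $u(x)$ and $v(Nx)$ for all $x\in\mathbb Z[1/\ell]$. So the stabilizer is $SL_2(\mathbb R)$, and $F=d$.

*Step 3: the branches of $R$ are isometries.* On a small general disc $U\subset\mathbb H$, lift the branches of $R$ to injective holomorphic maps $r_1,\dots,r_d:U\to\mathbb H$. Put
$$w=(\operatorname{Im}\tau)^{-2},\qquad w_i=|r_i'|^2(\operatorname{Im}r_i)^{-2}.$$
Then $\Delta\log w=2w$ and $\Delta\log w_i=2w_i$. Step 2 says $\sum w_i=d\,w$. Convexity of $(x_i)\mapsto\log\sum e^{x_i}$ gives
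$$2w=\Delta\log\sum_iw_i\ \ge\ \frac{\sum w_i\,\Delta\log w_i}{\sum w_i}=\frac{2\sum w_i^2}{d\,w}.$$
Hence $\sum(w_i-w)^2\le0$, and every $w_i$ equals $w$.

So each $r_i$ is the restriction of an element of $SL_2(\mathbb R)$. This element lies in $\Gamma_\varphi$, since $\varphi r_i=\varphi$ on $U$. Thus $\Gamma_\varphi$ is transitive on the fibres over $\varphi(U)$, and $\Gamma_\varphi\backslash\mathbb H^*\to X(\mathbb C)$ has degree one. ∎

**Proof of Theorem A(2).** By Theorem A(1) and Chebyshev's estimate, there is a prime $\ell\nmid N$ with $\ell\le C\log g$. So Proposition 5.1 applies once $g$ exceeds an effective absolute constant. For the remaining $g$, Theorem A(1) bounds $N$. ∎

**Proof of Corollary B.** The curves of genus at least two dominated by a given $X_1(N)$ form a finite computable set, and isomorphism of such curves is decidable [BGGP, Lemma 5.1, Theorem 5.5, Proposition 5.8]. So (1) and (2) follow from Theorem A.

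For (3), all endomorphisms of $J_0(p)_{\mathbb C}$ are defined over $\mathbb Q$ [Ri1], and hence so are all its abelian subvarieties. A map to a curve of genus at least two is determined by its space of pulled-back differentials [BGGP, Proposition 2.11]. So the given map descends to $\mathbb Q$.

Its composite with $X_1(p)\to X_0(p)$ is reduced, since $X_1(1)$ has genus zero. It is therefore standard, with a group $\Gamma\supsetneq\Gamma_0(p)$.

The image of $\Gamma$ in $PSL_2(\mathbb R)$ lies in $PGL_2^+(\mathbb Q)$. It fixes a vertex or an edge midpoint in the Bruhat–Tits tree at each prime. Away from $p$, the group $\Gamma_0(p)$ fixes only the standard vertex, and at $p$ it fixes only one closed edge. So $\Gamma$ lies in $\Gamma_0^+(p)$ or in one of two conjugates of $SL_2(\mathbb Z)$. The subgroup $\Gamma_0(p)$ is maximal in all three, and the last two have genus zero. Hence $\Gamma=\Gamma_0^+(p)$. ∎

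## 6. Other ground fields

A modular curve over $k$ comes from a modular curve over $k\cap\overline{\mathbb Q}$ [BGGP, Remark 1.13]. So it suffices to prove Theorem C for number fields and for $\overline{\mathbb Q}$.

For a number field it follows from Corollary 3.3 and the Shafarevich conjecture, proved in [Fa]. Over $\overline{\mathbb Q}$ the height bound is not enough by itself, because we have no bound on the degree of the field of definition.

In this section abelian varieties are over $\overline{\mathbb Q}$. Call a set of them *bounded* if their dimensions and stable heights are bounded. Call it *finite* if it has finitely many isomorphism classes. For an abelian subvariety $B\subset A$, one has [Ré]
$$h(B)+h(A/B)\le h(A).$$
With (2.3), this shows that boundedness is preserved by passing to abelian subvarieties and to quotients by them. It is also preserved by products and Galois conjugation.

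Finiteness of bounded sets within an isogeny class has been studied by Mocz and by Kisin and Mocz. We prove directly the cases we need.

**Proposition 6.1.** *A bounded set of abelian varieties isogenous to products of CM elliptic curves is finite.*

*Proof.* The height of a CM elliptic curve tends to infinity with its discriminant; see [BHK, §4]. An abelian variety isogenous to a power of a CM elliptic curve is isomorphic to a product of elliptic curves [La]. This proves the proposition for isotypic varieties.

By induction on the number of isotypic components, it remains to bound $|A'\cap A''|$ when $A=A'+A''$ and $\operatorname{Hom}(A',A'')=0$. For an abelian subvariety $W\subset A''$, with bars denoting images in $A/W$, we have
$$|A'\cap A''|=|A'\cap W|\cdot|\bar A'\cap\bar A''|.$$
Using this repeatedly on both sides, we reduce to a bounded set of surfaces $A=E_1+E_2$, where the $E_i$ have CM by distinct fields $K_i\subset\overline{\mathbb Q}$. There are finitely many choices for the $K_i$, so fix them. Normalize their actions to be the natural ones on tangent spaces.

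Fix a prime $\ell$. Write $T=T_\ell A\subset V_1\oplus V_2$, where $V_i=V_\ell E_i$. Let $T_i=T\cap V_i$, and let $T^i$ be the projection of $T$ to $V_i$. The $\ell$-part of $|E_1\cap E_2|$ is $[T^1:T_1]$.

Choose $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ nontrivial on $K_1$ and trivial on $K_2$. The map $\sigma:V_\ell A\to V_\ell({}^\sigma A)$ is $K_1$-antilinear on $V_1$ and $K_2$-linear on $V_2$. Let $p:A\to E=A/E_1$ be the quotient map, and choose a quasi-isogeny $\beta:{}^\sigma E\to E$. Then $\beta\sigma$ acts on $V_2$ by an element of $(K_2\otimes\mathbb Q_\ell)^\times$. Since $K_2^\times$ is dense in that group, we can choose $\beta$ so that
$$(\beta\sigma-1)T^2\subset T_2.$$

Let $B\subset A\times{}^\sigma A$ be the identity component of the kernel of a nonzero integral multiple of $(a,a')\mapsto p(a)-\beta({}^\sigma p(a'))$. Let $S$ be the quotient of $B$ by its $K_2$-isotypic component. By the choice of $\beta$,
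$$T_\ell S=\{(x,\sigma x'):x,x'\in T^1,\ x-x'\in T_1\}.$$

As $A$ and $\ell$ vary, the surfaces $S$ form a bounded set, and each is isogenous to $E_1^2$. So they form a finite set. Hence one nonzero algebraic integer $\theta\in K_1$ with $\bar\theta=-\theta$ acts on all of them. For $x\in T^1$, we get
$$\theta(x,\sigma x)=(\theta x,\sigma(-\theta x))\in T_\ell S.$$
Thus $2\theta T^1\subset T_1$ for every $\ell$, and $|E_1\cap E_2|$ divides the norm of $2\theta$. ∎

**Proposition 6.2.** *A bounded set of abelian subvarieties of the $J_1(N)_{\overline{\mathbb Q}}$, with $N$ varying, is finite.*

*Proof.* We use the following standard facts [Ri2, Sh]. Fix a prime $\ell$, with cyclotomic character $\chi_\ell$.

- The Galois module $V_\ell J_1(N)\otimes\overline{\mathbb Q}_\ell$ is a direct sum of two-dimensional representations $W$ attached to newforms. The diamond operators act on each by scalars.
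- For each $\sigma$ there is a diamond operator $\delta_\sigma$ with $\det(\sigma|W)=\chi_\ell(\sigma)\,\delta_\sigma|W$ for all $W$.
- No open subgroup acts on a $W$ by scalars. If the newform has no CM, then $W$ is irreducible under every open subgroup.
- The abelian variety of a CM newform is geometrically isogenous to a power of a CM elliptic curve.

Write each $A$ in our set as $A^{\rm nc}+A^{\rm cm}$, the sum of its non-CM and CM parts. Both parts range over bounded sets. The $A^{\rm cm}$ form a finite set by Proposition 6.1.

*Step 1: the $A^{\rm nc}$ form a finite set.* Let $\psi:W\to W'$ be a nonzero map between non-CM summands that commutes with an open subgroup. By Schur's lemma, such maps span a Galois-stable line. So $\sigma\psi=\epsilon(\sigma)\psi\sigma$ for a character $\epsilon$. Taking determinants gives $\epsilon^2=\det W'/\det W$. Hence $\delta_\sigma^{-1}\sigma^2$ commutes with $\psi$.

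It follows that $\delta_\sigma^{-1}\sigma^2$ commutes with every geometric endomorphism of the non-CM part of $J_1(N)$. Since $B=A^{\rm nc}$ is the image of such an endomorphism,
$${}^{\sigma^2}B=\delta_\sigma B.$$
So $B$, with its induced polarization, is isomorphic to its conjugate by every square in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

Zarhin's trick builds a principal polarization on $(B\times B^\vee)^4$ from this polarization and four integers depending only on its degree. The resulting point of the coarse moduli space $\mathcal A_{8\dim B}$ is fixed by all squares. It is therefore defined over the compositum $\mathbb Q^{(2)}$ of all quadratic fields.

Its Faltings height is $8h(B)$, so its Weil height is bounded [Fa, Pa]. By Bombieri and Zannier [BZ], $\mathbb Q^{(2)}$ has only finitely many elements of bounded height. So the varieties $(B\times B^\vee)^4$ form a finite set. Each has only finitely many abelian subvarieties up to isomorphism [LOZ], which proves Step 1.

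*Step 2: $|A^{\rm nc}\cap A^{\rm cm}|$ is bounded.* We may now assume $A^{\rm nc}\cong B_1$ and $A^{\rm cm}\cong B_2$ for fixed $B_1,B_2$. Choose a number field $L$ over which the $B_i$ and all their endomorphisms are defined.

By [Fa], each irreducible constituent $U$ of $V_\ell B_i\otimes\overline{\mathbb Q}_\ell$ remains irreducible under open subgroups of $\operatorname{Gal}(\overline{\mathbb Q}/L)$. Since no open subgroup acts on $W$ by scalars, the maps $U\to W$ commuting with some open subgroup form a space of dimension at most one. The Galois group of $L$ acts on it by a character. Hence every homomorphism $B_i\to J_1(N)$ is defined over $L^{\rm ab}$.

All torsion points of $B_2$ are defined over $L^{\rm ab}$. So $A^{\rm nc}\cap A^{\rm cm}$ embeds in $B_1(L^{\rm ab})_{\rm tors}$. This group is finite because $B_1$ has no CM factor [Za].

Thus $A$ is a quotient of $B_1\times B_2$ by a subgroup of bounded order, and there are finitely many such quotients. ∎

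**Lemma 6.3.** *For a parametrization $\varphi$ over $\overline{\mathbb Q}$, the order $n$ of the kernel of $\varphi^*:J\to J_1(N)$ is bounded in terms of $g$.*

*Proof.* By Theorem D and (2.4), we can choose a complex embedding for which $\rho(X)$ is bounded below in terms of $g$. Represent classes in $H^1(X,\mathbb R)$ by harmonic forms, with norm $\|\alpha\|^2=\int\alpha\wedge*\alpha$. The lattice $H^1(X,\mathbb Z)$ has covolume one and minimum $\rho(X)$.

The classes $\alpha$ with $\varphi^*\alpha$ integral form a lattice $\mathcal L\supset H^1(X,\mathbb Z)$ of covolume $1/n$. By Minkowski's theorem, it suffices to bound $\|\alpha\|$ from below for $\alpha\in\mathcal L\setminus H^1(X,\mathbb Z)$.

The function $\psi=\exp(2\pi i\int\alpha)$ lives on a nontrivial cyclic unramified cover of $X$, where it has mean zero. The map $\varphi$ lifts to that cover, so we may pull $\psi$ back to $\Gamma_1(N)\backslash\mathbb H$. Its Dirichlet energy there is $4\pi^2\|\alpha\|^2\deg\varphi$.

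By Schwarz–Pick, the hyperbolic area form $\nu$ dominates the pullback of the hyperbolic area form of $X$. Hence, for every constant $c$,
$$\int|\psi-c|^2\,\nu\ge4\pi(g-1)\deg\varphi.$$
Selberg's spectral gap $3/16$ [Se] now gives $\|\alpha\|^2\ge3(g-1)/(16\pi)$. ∎

**Proof of Theorem C over $\overline{\mathbb Q}$.** Fix $g$. By Theorem D, the Jacobians $J$ form a bounded set. By Lemma 6.3, the isogenies $J\to\varphi^*J$ have bounded degree, so the varieties $\varphi^*J\subset J_1(N)$ also form a bounded set. That set is finite by Proposition 6.2, and hence so is the set of Jacobians $J$.

Each $J$ has finitely many principal polarizations up to automorphism [NN]. Torelli's theorem completes the proof. ∎

## References

- [Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, IMRN 1996, 1005–1011.
- [BC] J.-B. Bost, F. Charles, *Quasi-projective and formal-analytic arithmetic surfaces*, arXiv:2206.14242.
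- [BG] F. Bars, J. González, *The automorphism group of the modular curve $X_0^*(N)$ with square-free level*, Trans. AMS 374 (2021).
- [BGGP] M. Baker, E. González-Jiménez, J. González, B. Poonen, *Finiteness results for modular curves of genus at least 2*, Amer. J. Math. 127 (2005), 1325–1387. Numbering as in arXiv:math/0211394.
- [BHK] Yu. Bilu, P. Habegger, L. Kühne, *No singular modulus is a unit*, IMRN 2020.
- [Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.
- [BZ] E. Bombieri, U. Zannier, *A note on heights in certain infinite extensions of $\mathbb Q$*, Rend. Lincei Mat. Appl. 12 (2001).
- [CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. AMS 38 (2025).
- [CU] L. Clozel, E. Ullmo, *Correspondances modulaires et mesures invariantes*, J. reine angew. Math. 558 (2003).
- [DI] F. Diamond, J. Im, *Modular forms and modular curves*, CMS Conf. Proc. 17 (1995).
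- [DO] M. Derickx, P. Orlić, *Morphisms on the modular curve $X_0(p)$ and degree 6 points*, arXiv:2506.21166.
- [Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).
- [GG] E. González-Jiménez, J. González, *Modular curves of genus 2*, Math. Comp. 72 (2003).
- [GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014).
- [KM] M. Kenku, F. Momose, *Automorphism groups of the modular curves $X_0(N)$*, Compositio Math. 65 (1988).
- [La] H. Lange, *Produkte elliptischer Kurven*, Nachr. Akad. Wiss. Göttingen (1975).
- [Li] Q. Liu, *Conducteur et discriminant minimal de courbes de genre 2*, Compositio Math. 94 (1994).
- [LOZ] H. Lenstra, F. Oort, Yu. Zarhin, *Abelian subvarieties*, J. Algebra 180 (1996).
- [LT] Q. Liu, J. Tong, *Néron models of algebraic curves*, Trans. AMS 368 (2016).
- [MB] L. Moret-Bailly, *La formule de Noether pour les surfaces arithmétiques*, Invent. Math. 98 (1989).
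- [NN] M. S. Narasimhan, M. V. Nori, *Polarisations on an abelian variety*, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).
- [Pa] F. Pazuki, *Theta height and Faltings height*, Bull. SMF 140 (2012).
- [Ré] G. Rémond, *Propriétés de la hauteur de Faltings*, Ann. Sc. Norm. Super. Pisa 23 (2022), 1589–1596.
- [Ri1] K. Ribet, *Endomorphisms of semi-stable abelian varieties over number fields*, Ann. of Math. 101 (1975).
- [Ri2] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601 (1977).
- [Sa] T. Saito, *Conductor, discriminant, and the Noether formula of arithmetic surfaces*, Duke Math. J. 57 (1988).
- [Se] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965).
- [Sh] G. Shimura, *On elliptic curves with complex multiplication as factors of the Jacobians of modular function fields*, Nagoya Math. J. 43 (1971).
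- [Su] X. Sun, *On relative canonical sheaves of arithmetic surfaces*, Math. Z. 223 (1996).
- [Wi] R. Wilms, *New explicit formulas for Faltings' delta-invariant*, Invent. Math. 209 (2017).
- [Za] Yu. Zarhin, *Endomorphisms and torsion of abelian varieties*, Duke Math. J. 54 (1987).
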